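# Full exceptional collections on moduli spaces of stable sheaves on the projective plane

Claude

*Autonomous unpublished manuscript*

## 1 Introduction

Klyachko [Kl] and Weist [We] computed the Euler characteristics of the moduli spaces of stable bundles of rank two and three on $\mathbb P^2$ by a reduction to configurations of subspaces. The goal of this paper is to show that, in every rank, the Euler characteristic of the compactified moduli space counts the members of a basis of its derived category. We prove that **the moduli space of stable sheaves of any positive rank and primitive class on $\mathbb P^2$ has a full exceptional collection** (Theorem 5.4).

Ellingsrud and Strømme [ES] showed that the cohomology of these spaces is algebraic and torsion free. In rank one the theorem follows from the derived McKay correspondence, see [BKR], [Ha], [KrS]. Ballard [Ba] studied wall crossing in rank two on rational surfaces by varying the polarization, which is not possible on $\mathbb P^2$. Full exceptional collections are also known for toric varieties [Ka] and for certain quotients by groups of rank two [HLK]. Related decompositions of stacks are constructed in [BPT]. The difficulty in higher rank is that the minimal model program crosses walls at which both stable factors occur with multiplicities, so the formula for a standard flip does not apply.

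We index exceptional objects by points of the plane, the eigenvalues of quantum multiplication by $c_1$, and mutate them as the points move. This picture goes back to Dubrovin [Du] and Seidel [Se]. The equations for the points are the Toda and Bethe equations of [GK] and [NS]. The first problem is to show that the mutated objects do not depend on the path. In Section 3 we do this for certain varieties of flags, using the Hartogs phenomenon.

In Section 4 we pass to the stack of flagged representations of a subspace quiver. There the speed at which a point escapes to infinity measures Harder–Narasimhan instability. The points which do not escape therefore decompose the derived category of the semistable locus.

In Section 5 we realize the moduli space of sheaves as a critical locus in a moduli space of such representations. Using a lemma of [BDLP], we show that each piece of the decomposition contributes either nothing or an exceptional collection.

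## 2 Notation and terminology

We work over $\mathbb C$. We write $D(X)$ for the bounded derived category. Subcategories are thick, and $\mathrm{Hom}$ includes all degrees.

### 2.1 Representations of quivers

A representation $X$ is $\theta$-semistable if $\theta(X)=0$ and $\theta(U)\le0$ for all subrepresentations $U$. Given a positive linear form $m$, the *type* of $X$ is the list of dimension vectors $e^k$ of its Harder–Narasimhan factors for the slope $\theta/m$. Its *instability* is
$$\mathrm{inst}(X)=\Big(\sum_k\theta(e^k)^2/m(e^k)\Big)^{1/2}.$$

Consider the quiver with arrows $a_k:1\to2$, $b_k:2\to3$, $c_k:3\to1$ for $k=1,2,3$, and the function $W=\sum\epsilon_{jkl}\,\mathrm{tr}(c_lb_ka_j)$. Its critical points are the $\mathbb Z/3$-graded $\mathbb C[x_1,x_2,x_3]$-modules. We call them *$J$-modules*, and *Beilinson modules* if $c=0$. Put $\delta=(1,1,1)$. The following argument is taken from [BMP] and [BDLP].

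**Lemma 2.1** *Let $e$ be a dimension vector which is not a multiple of $\delta$.*

1. *Let $\theta(e)=0$, $\theta_1>0>\theta_3$ and $\theta_2\neq0$. Every $\theta$-stable $J$-module of dimension $e$ has $c=0$, and the equations $\partial W/\partial c=0$ are transversal at it.*
2. *If $e$ is not a multiple of a unit vector, there is a nonempty open cone of $\theta$ with $\theta(e)=0$ for which no stable $J$-module has dimension proportional to $e$.*

*Proof.* Cubic polynomials act on a stable module by scalars. If one of these is nonzero, some $x_k$ is invertible and $e$ is a multiple of $\delta$. So all paths of length three vanish. If $\theta_2>0$, the submodule generated by the image of $c$ lives at the vertices $1,2$, and hence is zero. The case $\theta_2<0$ is dual. A failure of transversality would give a nonzero $c$ for which $(a,b,c)$ is a $J$-module, and this module would be stable.

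For the second part take $\theta$ with nonzero entries close to $(e_3-e_2,\,e_1-e_3,\,e_2-e_1)$. After a cyclic renumbering we have $\theta_1>0>\theta_3$, so $e_2\le e_1,e_3$. If there is a stable module of dimension $e$, the dimension of the moduli space is
$$1-(e_1^2+e_3^2-2e_2^2)-3(e_1-e_2)(e_3-e_2).$$
This is negative under our hypotheses. The same holds for all dimension vectors proportional to $e$. $\square$

### 2.2 Moduli spaces of sheaves on the projective plane

Let $\mathcal M=\mathcal M(r,c_1,c_2)$ be the moduli space of Gieseker semistable sheaves of rank $r\ge1$. We assume that the class is primitive, i.e. $\gcd(r,c_1,\chi)=1$. Then all these sheaves are stable and $\mathcal M$ is smooth and projective. We may assume $\dim\mathcal M>0$. The monads with terms $\mathcal O(-1)$, $\Omega^1(1)$, $\mathcal O$ give the following description, see [DLP], [Ma].

**Theorem 2.2** *There are a primitive vector $e\neq\delta$ and a stability $\theta$ such that $\mathcal M$ is the moduli space of $\theta$-semistable Beilinson modules of dimension $e$. All of these modules are stable.*

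We may perturb $\theta$. We may also assume $\theta_1>0>\theta_3$, since stability forces these signs wherever the corresponding entry of $e$ is nonzero.

### 2.3 Matrix factorizations

Let $X$ be a smooth quotient stack mapping to a projective variety $M_0$. A subcategory $\mathcal A\subset D(X)$ is *$M_0$-linear* if it is invariant under an ample line bundle of $M_0$.

Let $f$ be a function on an open set $U\subset M_0$. Consider the complexes on the derived zero fibre of $f$ whose direct image lies in $\mathcal A|_U$, modulo perfect complexes. We denote the idempotent completion of this category by $\mathrm{MF}(\mathcal A;U,f)$. We use the following facts, see [Or], [Pr], [HLP].

* For admissible $\mathcal A$ it depends only on the $M_0$-linear category $\mathcal A$. It takes $M_0$-linear semiorthogonal decompositions to semiorthogonal decompositions.
* Its objects are supported on the critical locus of $f$. An object supported on a closed set is a summand of one represented by a complex supported on that set.
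* For $f=0$ it vanishes only if $\mathcal A|_U=0$.

## 3 Markings and varieties of flags

### 3.1 Markings

Let $S\subset\mathbb C$ be finite and let $\mathcal D$ be a Hom-finite triangulated category. An *arc* is an embedded path from a point of $S$ to $+\infty$ which avoids the other points.

**Definition 3.1** A *marking* of $S$ by $\mathcal D$ assigns to every isotopy class of arcs a subcategory generated by an exceptional collection. We require that any system of disjoint arcs, one for each point and numbered from top to bottom, gives a semiorthogonal decomposition of $\mathcal D$. The marking is *simple* if each subcategory is generated by one exceptional object.

Thus there are no morphisms from lower arcs to upper arcs. A decomposition for one system of arcs extends uniquely to a marking, by mutations. Hence markings can be transported when the points move without colliding. A *family* of markings is one which is locally constant in this sense and single valued. Points lying in small disjoint discs can be merged.

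We also allow sets $S$ which are finite in each right half-plane. Then $\mathcal D$ is to be the union of the categories marking these finite parts.

For a topological half-plane $\Pi$ reaching $+\infty$, let $\mathcal D_\Pi$ be generated by the arcs in $\Pi$. The *height* of $u\in S$ is $h=-\mathrm{Re}\,u$, and $\mathcal D_{\le c}$ belongs to the half-plane $h\le c$. This filtration determines the marking when the heights are distinct. For $E\neq0$ let $h_E$ be the least $c$ with $E\in\mathcal D_{\le c}$. The point of that height is the *top* of $E$. The definition gives the following rules.

* **(M1)** If $S$ and $\Pi$ move and no point leaves $\Pi$, then $\mathcal D_\Pi$ increases.
* **(M2)** If $\Pi$ is cut into an upper part $\Pi'$ and a lower part $\Pi''$, then $\mathcal D_\Pi=\langle\mathcal D_{\Pi'},\mathcal D_{\Pi''}\rangle$.
* **(M3)** If the height of another point falls below that of $u$, the filtration step at $u$ grows, and its graded piece is mapped by an equivalence. So $h_E$ is continuous, and the top can only jump to a point which overtakes it from below.

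**Lemma 3.2** *Let $U\subset\hat U$ be a Hartogs figure in its polydisc, or a connected tube domain in its convex hull, possibly multiplied by a ball. Let $S$ be the zero set of a monic polynomial with coefficients holomorphic on $\hat U$ and with discriminant locus $\Delta\ne\hat U$. Then a family of markings over $U\setminus\Delta$ extends uniquely to $\hat U\setminus\Delta$.*

*Proof.* By the theorems of Hartogs and Bochner, $\hat U$ is the envelope of holomorphy of $U$. So $\hat U\setminus\Delta$ is that of $U\setminus\Delta$, see [Dl]. The fundamental group of a domain surjects onto that of its envelope [Ke]. Hence the monodromy is trivial. $\square$

### 3.2 Trees of subspaces

Take a rooted tree and write $v^+$ for the parent of a vertex $v$. Let $Y$ be the variety of subspaces $U_v\subset U_{v^+}$ of dimensions $d_v$, where the root subspace lies in $\mathbb C^K$. The line bundles $L_v=\det U_v^\vee$ form a basis of $\mathrm{Pic}\,Y$. The anticanonical class is $\omega=\sum k_vL_v$ with $k_v=d_{v^+}-\sum_{w^+=v}d_w$. We assume that all $k_v$ are positive.

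For $t=\sum t_vL_v\in\mathrm{Pic}(Y)_{\mathbb C}$ put $q_v=e^{-t_v}$. Consider monic polynomials $Q_v(z)$ of degree $d_v$ with
$$Q_{v^+}\equiv\pm\, q_v\prod_{w^+=v}Q_w\pmod{Q_v},\tag{1}$$
where $Q_{v^+}=z^K$ for the root. A change of signs only translates $t$, so we do not record the signs.

The equations are homogeneous with $\deg q_v=k_v$. At $q=0$ they present $H^*(Y)$. So the solution scheme $\Lambda(Y)$ is finite and flat of degree $\chi(Y)$ over the space of $q$.

When all $q_v\neq0$, the polynomials $Q_v$ and $Q_{v^+}$ have no common root, since such a root would propagate down to a leaf. Let $\sigma_v$ be the sum of the roots of $Q_v$ and put $u=\sum k_v\sigma_v$. Evaluate (1) at each root, multiply its logarithmic differential by that root, and add. This gives
$$du=-\sum_v\sigma_v\,dt_v.\tag{2}$$
The values of $u$ over $t$ form the *spectrum*. Translation of $t$ along $\omega$ rescales it. In all our cases it is simple for general $t$.

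For a complete flag, (1) is the recursion for the characteristic polynomials of the upper left blocks of a tridiagonal matrix. For $Fl(1,\dots,n;K)$, the Euclidean algorithm recovers all $Q_v$ and $q_v$ from $Q_n$. So in this case $\Lambda$ is smooth, and $(q,\sigma)$ embeds it as a Lagrangian in the cotangent bundle of the torus.

At a smooth point such a Lagrangian has a generating function. This is a germ with an isolated critical point and critical value $u$, see [AGV].

**Definition 3.3** A *system* on $Y$ is a family of simple markings of the spectrum by $D(Y)$, defined off the discriminant. We require that the marking at $t+2\pi iL$ is the marking at $t$ tensored with $L^{-1}$. The system is *robust* if near each $t$ it is pulled back from a family over the complement of the discriminant in the miniversal deformation of the union of these germs.

A robust system extends to all small deformations of the Lagrangian.

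On $\mathbb P^m$ the spectrum is a regular $(m+1)$-gon, and the $\mathcal O(k)$ on radial arcs form a system.

For a product, attach tensor products to horizontal arcs. If $u_i+u'_a$ and $u_j+u'_b$, with $i\ne j$ and $a\neq b$, pass through the same imaginary part, their factors are ordered oppositely. So the two objects are orthogonal. All other crossings are mutations in one factor. This gives the *product marking*. In particular $\mathbb P^m\times\mathbb P^n$ has a robust system, because for nondegenerate critical points robustness just means that colliding objects are orthogonal.

We use three kinds of bundles $Y\to Y'$, with fibre denoted by $Z$:

* forgetting a vertex with at most one child, whose dimension differs by one from that of its child or its parent, so that $Z=\mathbb P^m$;
* the fibre product of two such bundles;
* $Fl(K)\to\mathbb P^{K-1}$, where we keep only the line or only the hyperplane.

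Split $\mathrm{Pic}(Y)_{\mathbb Q}=\mathrm{Pic}(Z)_{\mathbb Q}\oplus\mathrm{Pic}(Y')_{\mathbb Q}$ by requiring weight zero for the centre of the structure group. Put $t=(t_Z,\,t'-\log\rho\cdot\omega')$ and divide the roots belonging to $Y'$ by $\rho$.

*As $\rho\to0$, the scheme $\Lambda(Y)$ tends holomorphically to $\Lambda(Z)\times\Lambda(Y')$, where the second factor is translated by a locally constant torsion point.*

Indeed, for $Z=\mathbb P^m$ let $x^{m+1}=\pm q_v$ and let $w$ be the child of $v$. To first order we have $Q_v=(z-x)Q_w$ or $Q_{v^+}=(z-x)Q_v\pm q_vQ_w$. Eliminating $Q_v$ leaves the equations of $Y'$, with $q_w$ and $q_{v^+}$ multiplied by $x$ and $x^m$ in some order.

For the hyperplane, its parameter is multiplied by $Q_{K-2}(0)+O(\rho)$. In the limit the $(K-1)$-th power of this number is a resultant, equal to $\pm\prod_{j\le K-2} q_j^j$. The case of the line follows by reversing the tridiagonal matrix. Comparing degrees shows that we have found all solutions.

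Let $Y=Y_0\to Y_1\to\cdots$ be a tower of projective bundles of the first kind. We assume that it ends in a point or in $Gr(n,K)$ with $K$ prime. Its *chamber* is the cone spanned by $\pm\omega_0,\omega_1,\omega_2,\dots$. When $\mathrm{Re}\,t$ is deep in the chamber, the spectrum consists of iterated small polygons and is simple. Here we use that, for $K$ prime, different sets of $n$ distinct $K$-th roots of unity have different sums.

**Lemma 3.4** *Let $\pi:Y\to Y'$ be a $\mathbb P^m$-bundle of connected smooth projective varieties.*

1. *If $D(Y)=\langle\mathcal A,\mathcal A(1),\dots,\mathcal A(m)\rangle$ is $Y'$-linear, then $\mathcal A=\pi^*D(Y')\otimes\mathcal O(k)$ for some $k$.*
2. *For bundles of the first kind, a system on $Y$ induces one on $Y'$, and is determined by it up to a line bundle. Robustness is inherited.*

*Proof.* Restrict to a fibre [Ku] and let $A\in\mathcal A$. The complex $A^\vee\otimes A$ has no cohomology in the twists $-1,\dots,-m$. So it is a sum of shifts of $\mathcal O$. Hence $\mathrm{End}\,A$ is the graded matrix algebra of the fibre of $A$ at any point. Its idempotents split $A$ into shifts of one line bundle. This proves the first part.

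For small $\rho$ the spectrum forms $m+1$ clusters. Line bundles from $Y'$ preserve them and $\mathcal O(1)$ rotates them. So each cluster is marked by $D(Y')$, and one cluster determines the others. The limit $\rho\to0$ is a system on $Y'$.

For robustness at $t'_0$, take a small disc through $t'_0$ whose boundary avoids the discriminant. Near its boundary the marking extends to all small values of $\rho$ and of the deformation parameters. It also extends to a neighbourhood of the whole disc at one small $\rho\ne0$. This is a Hartogs figure, so Lemma 3.2 applies. $\square$

In particular, over the chamber of a tower ending in a point, a system consists of line bundles and is unique up to twist.

**Lemma 3.5** *Let $Y\to Y'$ be one of the three kinds of bundles. Suppose that $Z$ and $Y'$ have robust systems. Then $Y$ has a robust system for $\mathrm{Re}\,t_Z$ and $\mathrm{Re}\,t'$ in given compact sets and $\rho$ small.*

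*Proof.* Exceptional objects on $Z$ are equivariant for the structure group [Po]. They give relative exceptional objects $E_j$ and decompositions of $D(Y)$ into the pieces $\pi^*D(Y')\otimes E_j$, compatible with mutation.

Mark the cluster of $E_j$ by the system of $Y'$. Its parameter is $t'$, translated by a constant and by $2\pi i$ times the rational multiple of the determinant which has the central weight of $E_j$. In a chamber of $Z$ all $E_j$ are line bundles. There the periodicity of $\Lambda(Y)$ shows that this is the torsion translation occurring in the limit. This persists under continuation, because mutation preserves central weights. The rule is compatible with twisting by $\mathrm{Pic}\,Y$.

In mixed Darboux coordinates, the limit formula gives generating functions
$$F_Z(\,\cdot\,;\rho)+\rho F_{Y'}+O(\rho^2).$$
Add the miniversal parameters of $F_Z$ and $F_{Y'}$. We first check robustness at three kinds of points.

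* The spectrum of $Z$ is simple. Then each cluster is a small deformation of $\Lambda(Y')$.
* The spectrum of $Y'$ is simple, and just two nondegenerate critical points of $F_Z$ have the same value. The double mutation of their pair is trivial, so the pair is orthogonal. Then the two pieces of $D(Y)$ are orthogonal.
* The spectrum of $Y'$ is simple, and the only degeneration of $F_Z$ is an $A_2$ singularity. The triple mutation of the pair is trivial, so its Hom space has dimension one. Choose lifts of equal central weight. The relative Hom is then trivial, and the two pieces generate $D(A_2)\otimes D(Y')$. Scale the $A_2$ coordinate by $\rho^{1/3}$. The function becomes a small deformation of $\rho(y^3-ay+F_{Y'})$, and we use the product marking.

In the product of the two miniversal bases choose a polydisc $D\times D'$ with $D$ one-dimensional. We can arrange that $\partial D\times D'$ avoids both discriminants and that one slice $D\times\{\tau\}$ contains only the three kinds of points. For small $\rho$ we obtain a Hartogs figure, also after adding further small deformation parameters. Apply Lemma 3.2. $\square$

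The lemma is local in $t'$. We will also use it when the system on $Y'$ is given only over a tube.

### 3.3 Existence of systems

**Proposition 3.6** *For $K\ge3$ the variety $H=Fl(1,K-1;K)$ has a robust system.*

*Proof.* It is a divisor of type $(1,1)$ in $X=\mathbb P^{K-1}\times\mathbb P^{K-1}$. Equations (1) read
$$z^K\mp q_2(z-x)=Q(z)(z-y),\qquad Q(x)=\pm q_1,$$
and $u=(K-1)(x-y)$. So $(y,q_2)$ are coordinates on $\Lambda(H)$, and
$$x^K=\pm q_1(x-y),\qquad y^K=\pm q_2(x-y).$$
Thus, up to a constant, the spectrum of $H$ consists of the $K/(K-1)$-th powers of the spectrum of $X$.

Lift the spectrum of $X$ to the universal cover of $\mathbb C^*$. Radial arcs give a helix $(A_j)$ with $A_{j+K}=A_j(1,1)$, in which any $K^2$ consecutive objects form a full exceptional collection. There is a triangle
$$\mathrm{Hom}_X(A_i,A_{j-K})\to\mathrm{Hom}_X(A_i,A_j)\to\mathrm{Hom}_H(A_i,A_j).$$
So any $K(K-1)$ consecutive objects restrict to an exceptional collection on $H$. Restriction also preserves $\mathrm{Hom}(A_i,A_j)$ for $i\le j<i+K$, so it commutes with mutations and preserves the orthogonality of colliding objects. In a chamber the restricted collection is full by the projective bundle formula. We get a system on $H$ which is robust except possibly at $x=y=0$.

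At that point the singularity is $A_{K-1}$, and its deformation is $y^K-ay$ to leading order. On $X$, the $K$ points which collide at the origin give mutually orthogonal objects $B_i$, $i\in\mathbb Z/K$. They generate $\mathcal R$ in a decomposition
$$D(X)=\langle\mathcal R,\mathcal B,\mathcal B(1,1),\dots,\mathcal B(K-1,K-1)\rangle.$$
Twisting by $(1,1)$ and mutating through $\mathcal B$ sends $B_i$ to a shift of $B_{i+1}$. This operation commutes with restriction to $H$.

Up to shift, $\mathrm{Hom}(B_i,B_j(-1,-1))=\mathrm{Hom}(B_i,B_{j-1})$. So the only nonzero spaces of morphisms between different objects among $B_0|_H,\dots,B_{K-2}|_H$ are one-dimensional and join consecutive objects. These objects belong to the radial arcs at the singularity. They form the chain of vanishing cycles of $y^K-ay$, whose marking extends over the miniversal base [Se]. (This residual category of $H$ was computed in [KuS].) $\square$

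**Proposition 3.7** *The complete flag variety $Fl(K)$ has a robust system.*

*Proof.* The cases $K\le3$ are done. Let $K\ge4$. By induction and Lemma 3.5 there is a robust system over a connected tube which reaches all chambers whose towers end with the line. There is another one for towers ending with the hyperplane.

Since $Fl(K)\to H$ is a tower, Proposition 3.6 and Lemma 3.5 give a system over a third tube joining these two. By Lemma 3.4 the three systems agree after twisting.

For each $a$, the subspace $U_a$ is the first to be forgotten in one of these towers. The corresponding chamber has the edge $\omega_1=\omega-\alpha_a$, where $\alpha_a$ is the simple root. The system extends along every ray going deep into that chamber.

Thus we have a system over the tube above a thin neighbourhood of a tree, extended along $\mathbb R\omega$. Modulo $\omega$, the rays of the tree are as close as we like to the $-\alpha_a$. Since $\omega$ is a positive combination of all $\alpha_a$, the convex hull is the whole space. Lemma 3.2 gives a system.

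For robustness at $t_0$, replace the tree by a bounded part whose hull still contains $\mathrm{Re}\,t_0$. Deform $\Lambda$ by $t\mapsto t+\nabla f(\sigma)$, where $f$ runs through small polynomials spanning the algebra of the fibre over $t_0$. This deformation is versal at $t_0$, and Lemma 3.2 applies to it. $\square$

Now fix $d_0,\dots,d_l\ge1$ and an integer $\kappa>l$. Let $K$ be a large prime and $N=\lfloor K/(\kappa+1)\rfloor$. Let $Y_N$ parametrize subspaces
$$U_0\subset\mathbb C^{K-N},\qquad U_k\subset U_0\oplus\mathbb C^N\quad(1\le k\le l),$$
each with a complete flag. We use (1) also for $Y_N$, with the parent polynomials $z^{K-N}$ for $U_0$ and $z^NQ_{U_0}$ for $U_k$.

**Theorem 3.8** *The variety $Y_N$ has a system.*

*Proof.* Put $n=N+d_0$. By Lemma 3.4 the variety $F=Fl(1,\dots,n;K)$ has a robust system, and this induces one on $Gr(n,K)$. Let $Y$ be the fibre product of copies $F^0,\dots,F^l$ of $F$ over $Gr(n,K)$. Its degrees $k_v$ are positive since $K>(l+1)n$.

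Take the chamber of a tower $Y\to Gr(n,K)$. Two consecutive floors from different copies can be interchanged by Lemma 3.5, with fibre a product of two projective spaces. So for each $k$ we can move the floors of $F^k$ to the bottom. Lemma 3.5 with base $F^k$ then continues the system to the chamber of the tower
$$Y\to\cdots\to F^k\to Fl(1,\dots,n-1;K)\to\cdots\to\mathbb P^{K-1}.$$
The systems match by Lemma 3.4. The edges of the chambers reached include $L_n$ and the classes
$$2\sum_{i<j}L^k_i+(K-j+1)L^k_j\qquad(j<n,\ 0\le k\le l).$$
These form a basis. Solving from $j=n-1$ downwards shows that all coordinates of
$$\omega=2\sum_{k}\sum_{i<n}L_i^k+\big(K-(l+1)(n-1)\big)L_n$$
in this basis are positive. So Lemma 3.2 again gives a system on $Y$.

By Lemma 3.4 we can forget the subspaces of dimensions $n-1,\dots,d_k+1$ in $F^k$ for $k\ge1$. The result is a bundle with fibre $Y_N$ over the part $Fl(1,\dots,N;K)$ of $F^0$.

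Let the parameters $q$ of this base tend to zero. In the limit the remaining polynomials of $F^0$ are divisible by $z^N$, and division gives the equations of $Y_N$. The clusters of the spectrum are invariant under line bundles of the base. So their categories restrict to a marking on the fibre [Ku]. It is simple, as we see in a chamber. $\square$

## 4 Flagged representations of the subspace quiver

### 4.1 Passing to the limit

Let $R_d$ be the representation space of the quiver with arrows $k\to0$ for $1\le k\le l$. Let $G=\prod GL_{d_i}$, let $B$ be a Borel subgroup, and put $\mathcal Y=[R_d/B]$. Let $\mathcal D\subset D(\mathcal Y)$ be the part on which the scalars act trivially. It is Hom-finite and generated by line bundles.

We use the indices $j=(i,a)$ with $1\le a\le d_i$, and the coordinates $t_j$ in the basis $(U_{i,a}/U_{i,a-1})^\vee$. Put
$$T=\Big\{t:\ \sum t_j=0,\ \ |q_{i,a}|<1\text{ for }a<d_i\Big\}.$$
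Put $m_j=\kappa$ for $i=0$ and $m_j=1$ otherwise. Write $|p|^2=\sum m_j|p_j|^2$, $t^\sharp=(t_j/m_j)$ and $|t|=|t^\sharp|$.

In the equations of $Y_N$ substitute $z=N-x$, and multiply the parameters of $U_0$ and $U_k$ by $N^{K-N}$ and $N^N$. As $N\to\infty$, the powers of $z$ become $e^{-\kappa x}$ and $e^{-x}$. Let $p_j$ be the diagonal entries of the tridiagonal matrices in the coordinate $x$. After a translation of $\mathrm{Im}\,t$ fixed below, the product of all equations gives $\sum m_jp_j\in2\pi i\mathbb Z$. Let $\Lambda$ be the part of the limit on which this sum is zero.

The components of the union of the discs of radius $3$ about the $p_j$ divide the indices into *clusters*. By Gershgorin's theorem a cluster contains as many roots of $Q_{i,a}$ as indices $(i,b)$ with $b\le a$. Multiply the equations at all roots in a union $g$ of clusters. The factors inside $g$ cancel, so
$$\sum_{j\in g}m_jp_j=\sum_{j\in g}t_j+\sum\pm\log(x-x')+O(1)\pmod{\pi i}.\tag{3}$$
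Here $x$ is a root inside $g$ and $x'$ is a root outside.

Let $\mathrm{pr}$ be the orthogonal projection to the vectors which are constant on clusters. Subtracting a constant from $u$, we obtain
$$\mathrm{Re}\,p=\mathrm{pr}(\mathrm{Re}\,t^\sharp)+O(\log(2+|p|)),\qquad u=\tfrac12\sum m_jp_j^2+O(1+|p|),\qquad du=\sum p_j\,dt_j.\tag{4}$$
In particular $|p|^2\le C(1+\max(h,0)+|\mathrm{Re}\,t|^2)$. So a solution can be continued along any path in $T$, and $|p|$ grows at most linearly.

**Proposition 4.1** *Over $T$ there is a family of simple markings of the values of $u$ by $\mathcal D$, with $h_{E\otimes L}(t)=h_E(t+2\pi iL)$. There is a constant $C$ with the following property. Given $A$, if $s$ is large, $|t|\le s$, $\mathrm{Im}\,t$ is bounded and $c\le As^2$, then*
$$\langle L:\ 2\pi^2|L|^2\le c-Cs^2\rangle\ \subset\ \mathcal D_{\le c}(t)\ \subset\ \langle L:\ 2\pi^2|L|^2\le c+Cs^2\rangle.\tag{5}$$

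*Proof.* **Convergence.** Let $|t|=O(\log^2N)$. For a root $z$ belonging to one of the spaces $U_i$, put $z=Ne^{-\zeta/N}$. The argument for (3) shows that $\mathrm{Re}\,\zeta$ satisfies the first estimate of (4).

The product of all equations removes the linear term in $\zeta$ from $u$, except for a constant in $2\pi iN\mathbb Z$. Expanding the exponential gives the second formula of (4) for $|\zeta|\le N^{1/4}$. For all solutions it gives
$$h\ge c_0|\mathrm{Im}\,\zeta|^2-\tfrac12|\mathrm{Re}\,\zeta|^2-O(1+|\zeta|),\qquad c_0>0.$$
So for bounded $t$ the solutions of bounded height stay bounded as $N\to\infty$. Those with different constants lie in distant horizontal strips, and we keep only the middle strip.

**The rightmost point.** Order the indices as in the tower which builds first the flag of $U_0$ and then the other flags. Choose a real $\vartheta$ of sum zero such that $\vartheta^\sharp$ is strictly decreasing, and let $\mathrm{Re}\,t=R\vartheta$.

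Put $z_j=N-p_j$. Call a solution *separated* if the numbers $N\log|z_j|$ increase by at least $c_1R$ at each step, for a small fixed $c_1>0$. For such solutions the off-diagonal entries are exponentially small in $R$, as long as $\log(2+|\zeta|)=o(R)$. The Jacobian of $t$ with respect to the $\log z_j$ is then $-N(\mathrm{diag}(m_j)+o(1))$.

For fixed $N$ and $R\to\infty$ we are in a chamber, and all solutions are separated. The equations give
$$N\log|z_j/N|=-R\vartheta_j^\sharp+o(R)+O(\log N).$$
So the solutions remain separated down to $R=\log^2N$.

Now fix $R\ge R_0$ and maximize $\mathrm{Re}\,u$ over all solutions and all $\mathrm{Im}\,t$. The maximizer is separated also for $R\le\log^2N$, since a nontrivial cluster lowers $|\mathrm{Re}\,\zeta|^2$ by a fixed multiple of $R^2$. By (2) all its $z_j$ are real, and the second derivatives show that they are positive. By the formula for the Jacobian there is only one such solution. We take its $\mathrm{Im}\,t$ as the origin.

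This point is strictly rightmost for all $R\ge R_0$. So its object is the same as in the chamber, where it is a line bundle. We twist so that it is $\mathcal O$.

**Generation.** Take $R$ large and then $N$ large. Every solution with $|p|=O(R)$ is separated. To see this, continue it to $R=\log^2N$ and back, using (4).

The heights of these solutions at $R\vartheta+iy$ are therefore the numbers $f(y+2\pi L)$, one for each line bundle $L$, where
$$f(y)=\tfrac12|y|^2-\tfrac12R^2|\vartheta|^2+O(R\log R).$$
The second and third derivatives of the error are $O(R^{-1})$ and $O(R^{-2})$. Hence $f=\phi(\nabla f)$ for a convex function $\phi$, and $\nabla\phi(v)=(f'')^{-1}v$.

Follow a path $y(\tau)$ with $\nabla f=\tau v$. It satisfies $y'=\nabla\phi(\tau v)/\tau$. If the top of $\mathcal O$ has gradient $v'$, convexity gives
$$(h_{\mathcal O}-f)'=(v'-\tau v)\cdot y'\le(h_{\mathcal O}-f)/\tau.$$
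Since $h_{\mathcal O}=f$ for small $\tau$, we get $h_{\mathcal O}\le f$. By (M3) the top never leaves the branch $f(y)$.

So the point $f(y+2\pi L)$ is the top of $L$. Each graded piece is generated by any of its nonzero objects. By induction on the height, each filtration step is generated by the line bundles whose tops it contains.

For large $N$, restriction from $\mathcal D$ to $D(Y_N)$ is fully faithful on these finitely many line bundles. This follows from the quantization theorem [Te]: its bounds on the weights grow with $N$, and the framing coordinates do not occur in weight zero for the scalars. So we obtain markings by $\mathcal D$.

A loop in $T$ affects a given filtration step through only finitely many points. Its braid is also realized on $Y_N$ for large $N$. So the family is single valued and compatible with twists.

Finally take $R=s$ and move from $R\vartheta$ to $t$. By (4) the heights change by $O(s^2)$, which gives (5). $\square$

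### 4.2 Heights and instability

Let $P\supset B$ be parabolic. Let $\theta$ be a character of $P$ which is trivial on the scalars and ample on $G/P$, and let $L_\theta$ be its line bundle. A point of $[R_d/P]$ is a representation with partial flags. We define its instability with $m(d)=\kappa d_0+\sum_{k\geq1}d_k$, and pull this function back to $\mathcal Y$.

By the theory of Kempf and Ness ([Ne], see also [Ho]), the instability of a point is the infimum of $|\mu|/n$. Here $\mu$ runs through the highest weights of the irreducible submodules of $H^0(R_d\times G/P,L_\theta^n)$ which do not vanish at the point. Fix a general $t\in T$.

**Proposition 4.2** *Let $a>0$ and $E\in\mathcal D$. Then $E$ is supported on $\{\mathrm{inst}\ge a\}$ if and only if*
$$h_E(t+s\theta)\le-\tfrac12a^2s^2+o(s^2)\qquad(s\to\infty).$$

*Proof.* We first show that the condition on the support is equivalent to the following:
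$$\text{for each }a'<a:\qquad\mathrm{Hom}(L,E\otimes L_\theta^n)=0\quad\text{if }|L|\le a'n\text{ and }n\gg0.\tag{6}$$
Using a relative exceptional collection of line bundles, we reduce to objects on $[R_d/P]$. An irreducible module $V_\mu$ is filtered by line bundles of norm at most $|\mu|$. Conversely, by Bott's theorem $L$ is generated by modules $V_\mu$ with $|\mu|\le|L|+O(1)$, tensored with finitely many fixed line bundles.

By Serre vanishing, (6) is therefore a statement about the graded modules of sections of the cohomology sheaves of $E$ and of finitely many twists. It says that in large degree $n$ they contain no $V_\mu$ with $|\mu|\le a'n$. Their highest weights lie within bounded distance of those of the coordinate ring of the support. On the other hand, localizing at a highest weight vector of that ring produces an infinite progression of highest weights in its direction. This proves the equivalence.

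Now consider the parameter $t+(s+iy)\theta$ with $0\le y\le As$. Put $\lambda=\mathrm{pr}(\theta^\sharp)$ and $\chi=\mathrm{Im}\,p$. Write $\sqrt{2u}=w=\xi+i\eta$ with $\xi\ge0$. Up to relative errors $O(\log s/s)$, formula (4) gives
$$\xi^2-\eta^2=s^2|\lambda|^2-|\chi|^2,\qquad\xi\eta=s\langle\lambda,\chi\rangle.$$
By the Cauchy–Schwarz inequality $\nu=s^2|\lambda|^2-\xi^2\ge0$. So $\xi=O(s)$, and
$$s\,dw=(\xi+\nu/w)(ds+i\,dy).\tag{7}$$

We apply (M1) to several regions. We truncate each by $h\le C(s+y)^2$, a region which no point leaves. The other boundaries stay at distance of order $s$ from $w=0$. We let them recede slowly to absorb the errors, which costs an arbitrarily small part of $a$. Constants $C$ do not depend on $A$.

Assume the bound on $h_E$, and fix a large $s$. At $y=0$ the object $E$ belongs to the region
$$\big(\{\eta\ge0,\ \xi\ge a's\}\cup\{\eta\le0,\ \xi^2-\eta^2\ge a'^2s^2\}\big)\cap\{\eta\ge a'y-Cs\}.$$
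By (7) no point leaves it as $y$ grows. Indeed, $\xi$ increases for $\eta\ge0$, the function $\xi^2-\eta^2$ increases for $\eta\le0$, and $d\eta/dy\ge\xi/s$.

Take $y=As=2\pi n$. Then at $t+s\theta$ the object $E\otimes L_\theta^n$ belongs to a region with $\eta\ge a'y-Cs$. By (5), the line bundles with $2\pi|L|\le a'y-C's$ belong to a region below it. So (M2) gives (6) as $A\to\infty$.

Conversely, assume (6). At $y=s$ the object $E$ belongs to the region
$$\{-Cs\le\eta\le Cs+\xi y/s\}.$$
No point leaves it for $y\ge s$. Indeed, $\eta$ increases, and on the upper boundary
$$s\,\frac{d}{dy}(\eta-\xi y/s)=\nu\,(\xi-\eta y/s)/|w|^2\le0.$$
At $y=As=2\pi n$ cut this region along $\eta=a'y-C's$. By (5) and (6) there are no morphisms from the lower part to $E\otimes L_\theta^n$. So this object belongs to the upper part, where $\xi\ge(a'-C''/A)s$.

Now let $s$ grow. By (7), $\xi/s$ increases and $|\eta|$ decreases, up to accumulated errors $o(1)$ and $O(\log^2s)$. This gives the bound for $E\otimes L_\theta^n$ with $a'-C''/A$ in place of $a$. A fixed twist changes heights only by $O(s)$. Let $A\to\infty$ and $a'\to a$. $\square$

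### 4.3 The semistable locus

**Lemma 4.3** *Let a marked configuration move with $R\ge R_0$. Suppose that each point of height at most $c+2$ is either slow or fast. There are finitely many slow points, with speed and total displacement less than $1$. The heights of fast points decrease with speed greater than $2$.*

*Let $\mathcal N=\{E:h_E\to-\infty\}$, and assume that $\mathcal D/\mathcal N$ is Hom-finite. Then at each time the image of the filtration in $\mathcal D/\mathcal N$, up to height $c$, jumps only at the slow points and has the same graded pieces there. It defines a family of markings of the slow points.*

*Proof.* From the given time on, apply an isotopy of the plane of speed less than $1$ which holds the slow points fixed. The fast points still lose height.

By (M3), the filtration steps just above and just below a slow point increase, and their quotient is constant. Take the unions over all times. Then the step below a slow point equals the step above the preceding one, and the step below the first one is $\mathcal N$. Induction on the slow points gives the statement about the images. These have full exceptional collections, so they are admissible.

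If two slow points have equal heights, hold them fixed in that position. Their horizontal arcs give a semiorthogonal pair in the graded piece. When a fast point passes, one component is added to this decomposition and then divided out. This preserves semiorthogonality. So a crossing of slow points is a mutation in the quotient as well. $\square$

Fix a character $\theta_0$ as in Section 4.2. Let $M_0$ be the projective moduli space of $\theta_0$-semistable points of $[R_d/P]$. Let $\mathcal D_0$ be the quotient of $\mathcal D$ by the objects with unstable support.

Consider the parameters $t+R\theta_0$. Here $t$ may be arbitrary in the directions of the characters of $P$. Suppose that $|t|\le s$, $c\le s^2$ and $R\ge Cs$, with $s$ and $C$ large. Call a solution slow if $\mathrm{pr}(\theta_0^\sharp)=0$. By (4) all other solutions are fast.

For a slow solution, group the roots by joining those at distance less than $e^{-\varepsilon R}$, for a small fixed $\varepsilon$. Multiply the equations of one group. This shows that $R\theta_0$, evaluated on the numbers of roots in the group, is $O(\varepsilon R+s)$. Since $\theta_0$ is integral, the value is zero. Hence
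$$du/dR=O(e^{-\varepsilon R}).\tag{8}$$
By Proposition 4.2 and Lemma 4.3, the slow points are marked by $\mathcal D_0$.

Locally in $t$, the slow solutions of bounded height form a bounded finite analytic cover of a punctured disc with coordinate $e^{-R}$. This cover extends over the centre. We denote the limit by $\Lambda_0$. It satisfies (3) and (4).

Merge the points which have the same limit value, and call the resulting graded pieces *blocks*. Twisting by $L_{\theta_0}$ is a loop around $e^{-R}=0$, so it preserves the merged marking. In conclusion we have:

**Proposition 4.4** *For general $t$, the values of $u$ on $\Lambda_0$ are marked by $M_0$-linear subcategories of $\mathcal D_0$, compatibly with continuation and twists. Each block has a full exceptional collection. The blocks at the general points of an irreducible component of $\Lambda_0$ are equivalent as $M_0$-linear categories.*

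The last statement holds because these blocks are related by mutations.

## 5 Exceptional collections on moduli spaces of stable sheaves

### 5.1 Reduction to the subspace quiver

Let $e$ be as in Theorem 2.2. Take a sink $U_0$ of dimension $e_1+e_2+e_3$ and the following sources, omitting spaces of dimension zero:

* spaces $V_1,V_2,V_3$ of dimensions $e_1,e_2,e_3$;
* $\beta_i$ further spaces of dimension $e_i$;
* for $i\ne j$, a number $\alpha_{ij}$ of spaces of dimension $e_i+e_j$, each with a subspace of dimension $e_i$.

These subspaces define $P$. Consider the open set on which $V_1\oplus V_2\oplus V_3\to U_0$ is an isomorphism, and on which each further space and subspace projects isomorphically to its own summands $V_i$ or $V_i\oplus V_j$.

This open set is the stack of representations of dimension $e$ of a quiver $\tilde Q$ with three vertices and no loops. Let $\{i,j,k\}=\{1,2,3\}$. A source of the second kind gives arrows $i\to j$ and $i\to k$. A source of the third kind gives arrows $i\to k$, $j\to k$ and $i\to j$.

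If $\gamma_i$ of the further sources involve $e_i$, the net number of arrows $i\to j$ is $\gamma_i-\gamma_j+\alpha_{ij}-\alpha_{ji}$. We can prescribe the differences $\gamma_i-\gamma_j$ and make this number equal to $3$ for $j=i+1$. Then $\tilde Q$ is the quiver of Section 2.1 together with pairs of opposite arrows $x_\mu,y_\mu$. The critical points of
$$\tilde W=W+\sum_\mu\mathrm{tr}(x_\mu y_\mu)$$
are the $J$-modules.

We regard $\mathbb Z^3$ as a sublattice of the lattice of dimension vectors of partially flagged representations. On it the antisymmetrized Euler form $\langle\,,\rangle$ is that of $\tilde Q$, so $\langle\delta,\cdot\rangle=0$. The form $m$ has the coefficients $\kappa+1+\gamma_i$.

The open set is defined by the nonvanishing of determinants, and their weights cut out $\mathbb Z^3$. Let $\theta_0$ be a general positive integral combination of these weights. It is ample on $G/P$. A dimension vector bounded by ours on which $\theta_0$ vanishes lies in $\mathbb Z^3$. Our open set is the preimage of an affine open subset $U\subset M_0$. Its nilpotent representations lie over one point $0\in U$.

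A *type* is now a decomposition $\tau$ of $e$ into pairwise non-proportional dimension vectors $e^k$. Put $N_\tau(\theta)=\sum\theta(e^k)^2/m(e^k)$. As a rational function of $m$, this determines $\tau$ through its poles. So we can choose the $\gamma_i$ and $\kappa$ such that the finitely many forms $N_\tau$ are distinct. They remain distinct on the plane $\theta(e)=0$.

Call an integral $\theta$ in this plane *general* if the values $N_\tau(\theta)$ are distinct, non-proportional vectors bounded by $e$ have distinct slopes, and $\theta(\delta)\ne0$. We extend $\theta$ to a character of $P$.

For large $k$ put $\theta'=k\theta_0+\theta$. On the $\theta_0$-semistable locus, the $\theta'$-instability is the $\theta$-instability in the category of $\theta_0$-semistable objects. Elsewhere it is of order $k$.

By Lemma 4.3 and (8), the step $\mathcal D_{0,\le c}(t+s\theta)$ lies between the images of $\mathcal D_{\le c\pm1}(t+s\theta')$ for $c\le0$ and large $s$. So Proposition 4.2 has two consequences for $E\in\mathcal D_0$ and $b>0$.

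* **(A)** If $E$ is supported on $\{\mathrm{inst}\ge b\}$, then $h_E(t+s\theta)\le-\frac12b^2s^2+o(s^2)$.
* **(B)** For small $\varepsilon$ and large $s$, every object with $h_E(t+s\theta)\le-\frac12(b-\varepsilon)^2s^2$ is supported on $\{\mathrm{inst}\ge b\}$.

For (B), note that $|\mathrm{pr}(\theta'^\sharp)|$ takes only finitely many values. So it is at least $b$ at all points that low. Their heights keep decreasing with speed at least $b^2s-o(s)$.

### 5.2 The blocks which contribute

Let $Z$ be an irreducible component of $\Lambda_0$ and let $\mathcal P_Z$ be its block. Continue a general point of $Z$ along $t+s\theta$ with $\theta$ general. By (4), the vector $\lambda=\mathrm{pr}(\theta^\sharp)$ is constant as soon as $s$ is large compared with $\log(2+|p|)$ and $|\mathrm{Re}\,t|$. Its level sets define a type $\tau$ with $|\lambda|^2=N_\tau(\theta)$. We call it *a type of $Z$ for $\theta$*.

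**Lemma 5.1** *Let $f$ be a function on an open subset $U'\subset U$, and suppose $\mathrm{MF}(\mathcal P_Z;U',f)\neq0$. Then every type of $Z$ for $\theta$ is the Harder–Narasimhan type of a critical point of $f$ over $U'$.*

*Proof.* Put $b=|\lambda|$. The height of our point has derivative $-b^2s+O(\log s)$. At a large $s$, take a matrix factorization $F$ whose top is this point. Rule (M3) remains valid after applying MF.

A point which overtakes another from below has at most the same $|\lambda|$. Hence $h_F\ge-\frac12b^2s^2-o(s^2)$ from then on.

By (B), $F$ is supported on $\{\mathrm{inst}\ge b\}$. Suppose that no critical point has instability $b$. Then $F$ is supported on $\{\mathrm{inst}\ge b'\}$ for some $b'>b$. By Section 2.3 and (A) we get $h_F\le-\frac12b'^2s^2+o(s^2)$, a contradiction. Since $\theta$ is general, the instability determines the type. $\square$

**Lemma 5.2** *If $\mathrm{MF}(\mathcal P_Z;U,\tilde W)\ne0$, then $Z$ has a type whose parts are multiples of $\delta$ or of unit vectors.*

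*Proof.* Among the types of $Z$ for all general $\theta$, choose $\tau$ such that the form $N_\tau$ is maximal. We claim that $\tau$ is a type of $Z$ for every general $\theta_1$.

At $t+s\theta$ we have $|p|=O(s)$. The indices form groups $g$, one for each part of $\tau$, whose real parts differ by amounts of order $s$. Move along $t+(s+iy)\theta$ up to $y=s^2$.

The logarithms in (3) for a whole group have bounded imaginary parts. So the weighted mean $y_g$ of $\mathrm{Im}\,p$ on $g$ changes by $\lambda_gy+O(1)$. By (4), $dh/dy=\sum_g m(g)\lambda_gy_g+O(1)$. Therefore
$$h-\tfrac12\sum_gm(g)y_g^2=O(s^2).$$
By (4) each group has diameter $O(s)$. The imaginary parts of different groups now differ by amounts of order $s^2$.

Next move the real part from $s\theta$ to $s\theta_1$. As long as the groups stay apart, the $y_g$ change by $O(1)$ and $h$ changes by $O(s^2)$. So the diameters remain $O(s)$, and the groups do stay apart.

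Thus the resulting type $\tau_1$ for $\theta_1$ is obtained by splitting the parts of $\tau$ and collecting proportional vectors. By convexity $N_{\tau_1}\ge N_\tau$, so $\tau_1=\tau$. This proves the claim.

Suppose that a part $e'$ of $\tau$ is not of the stated form. Choose $\theta_1$ such that $\theta_1-\frac{\theta_1(e')}{m(e')}m$ lies in the cone of Lemma 2.1(2). Lemma 5.1 gives a semistable $J$-module of dimension $e'$. Its stable factors have dimensions proportional to $e'$, which is impossible. $\square$

**Lemma 5.3** *If a type of $Z$ contains a multiple of $\delta$, then the trivial type $(e)$ is not a type of $Z$.*

*Proof.* Call the polynomials of the spaces and subspaces in Section 5.1 *principal*. Let $Q_a,Q_b$ be consecutive principal polynomials of one flag, where we allow $Q_0=1$. Let $\Phi$ and $\Psi$ be the characteristic polynomials of the diagonal blocks $[a+1,b]$ and $[a+2,b]$. The recursion gives
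$$Q_b\equiv\Psi Q_{a+1}\pmod{Q_a},\qquad\Psi Q_{b-1}\equiv\pm q_{a+1}\cdots q_{b-1}Q_a\pmod{Q_b}.$$
So the principal polynomials satisfy the equations of the tree with the other vertices removed, up to constants and factors $\Psi^{\pm1}$. The resultant of $\Phi$ and $\Psi$ is a monomial in $q_{a+1},\dots,q_{b-1}$, so it is constant along our rays. On $\Lambda_0$ we have $Q_b=Q_a\Phi$.

At a general point of $Z$, call a point of $\mathbb C$ a *particle* if it is a root of a principal polynomial. Its multiplicities form its class. The argument for (8) shows that the class lies in $\mathbb Z^3$. The list of classes is the same at all general points of $Z$.

Follow a ray $t+s\theta$ along a sequence $s\to\infty$. We may assume that all comparisons of distances between roots stabilize. Say that particles are *bound* if their distance is smaller than every power of $s^{-1}$. Multiplying the equations near a bound set shows that its slope is $\mu=\lim\mathrm{Re}\,x/s$.

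Suppose that its class is $e$ or a multiple of $\delta$. Then it contains a root of each $\Phi$, so $\log|\Psi|=O(\log s)$ on it. For a subset $g$, multiply the principal equations and then pass to $\Lambda_0$. This gives
$$s\big(\theta(g)-\mu\,m(g)\big)=\pm\sum_{x\in g,\ x'\notin g}\langle x,x'\rangle\log|x-x'|+O(\log s),\tag{9}$$
where $x'$ runs through the bound set.

If the type contains a multiple of $\delta$, some bound set has such a class. Split it into subsets whose mutual distances are comparable to its diameter and whose own diameters are much smaller. For each subset the sum in (9) is $O(1)$, because $\langle\delta,\cdot\rangle=0$. So each subset has the slope of $\delta$, and its class is a multiple of $\delta$.

We repeat this inside one subset. The subsets split off earlier contribute $O(1)$ for the same reason. We arrive at a single particle whose class is a multiple of $\delta$.

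Now suppose that some ray has trivial type. Since $e$ is primitive, all particles form one bound set, with $\mu=0$. Apply (9) to the particle just found. We get $\theta(\delta)=0$, a contradiction. $\square$

### 5.3 The case of sheaves on the projective plane

**Theorem 5.4** *Let $r\ge1$ and $\gcd(r,c_1,\chi)=1$. The derived category of the moduli space $\mathcal M(r,c_1,c_2)$ of stable sheaves on $\mathbb P^2$ has a full exceptional collection.*

*Proof.* Take a general $\theta$ as in Theorem 2.2. The moduli space $M'$ of $\theta'$-stable partially flagged representations is smooth and projective, and it maps to $M_0$. Let $\tilde M\to M'$ be the bundle of complete flags.

Apply Lemma 4.3 to the blocks of $\mathcal D_0$ along $t+s\theta$. The slow points are those of trivial type. The argument for (8) shows that their principal roots approach one point exponentially fast. This point is $0$, because $\sum m_jp_j=0$.

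By (A) and (B), the quotient category is $D(\tilde M)$. So $D(\tilde M)$ is marked by finitely many blocks of trivial type.

As $s\to\infty$, the diagonal blocks of the tridiagonal matrices become nilpotent. Hence the values of $u$ tend to the spectrum of the fibre of $\tilde M\to M'$. Choose the parameters of this fibre deep in a chamber of a tower. The successive clusters of values are preserved by line bundles from the lower floors, and rotated by the relative $\mathcal O(1)$. By repeated use of Lemma 3.4(1), an innermost cluster is marked by $D(M')$. Thus
$$D(M')=\langle\mathcal P_1,\dots,\mathcal P_n\rangle$$
is an $M_0$-linear decomposition into blocks, each of which has the trivial type among its types.

Let $M^\circ\subset M'$ be the preimage of $U$. Suppose $\mathrm{MF}(\mathcal P_i;U,\tilde W)\neq0$. By Lemmas 5.2 and 5.3, this block also has a type consisting of multiples of unit vectors. A representation of $\tilde Q$ of that type is nilpotent, since there are no loops. Lemma 5.1 with $U'=U\setminus\{0\}$ and $f=0$ shows that $\mathcal P_i$ vanishes over $U\setminus\{0\}$.

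An exceptional object has connected support. So each exceptional generator of $\mathcal P_i$ either vanishes on $M^\circ$ or has proper support over $0$. Let $E_1,\dots,E_k$ be the generators of the second kind from all these blocks. They form an exceptional collection on $M^\circ$, and the categories $\mathrm{MF}(\langle E_j\rangle;U,\tilde W)$ generate $\mathrm{MF}(M^\circ,\tilde W)$.

Let $\mathbb C^*$ scale the arrows $c_1,c_2,c_3$ and $y_\mu$. By Lemma 2.1(1) the critical locus lies in the open set where the remaining arrows already form a stable representation. This set is a vector bundle over the moduli space of those representations. The function $\tilde W$ is the pairing with a transversal section of the dual bundle, whose zero locus is $\mathcal M$. By Knörrer periodicity ([Is], [Sh]), the category of graded matrix factorizations of $\tilde W$ on $M^\circ$ is therefore $D(\mathcal M)$.

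The $E_j$ are exceptional with proper support, so they are $\mathbb C^*$-equivariant [Po]. Each generates an admissible subcategory equivalent to that of a point, on which $\tilde W$ is zero. The graded matrix factorizations of a point are generated by one exceptional object. So we obtain an exceptional collection $\tilde E_1,\dots,\tilde E_k$ in $D(\mathcal M)$.

An object orthogonal to this collection remains so when we forget the grading. It then vanishes in $\mathrm{MF}(M^\circ,\tilde W)$, and hence is zero. So the collection is full. $\square$

The length of the collection is $\chi(\mathcal M)$. For $\gcd(r,c_1)=1$, the generating function of these numbers is that of the locally free loci multiplied by $\prod_{n\ge1}(1-q^n)^{-3r}$, see [Ko]. The values $3,15,36,69,\dots$ of [We] thus give:

**Corollary 5.5** *The moduli spaces $\mathcal M(3,-1,c_2)$ with $c_2=2,3,4,5,\dots$ have full exceptional collections of lengths $3,\ 42,\ 333,\ 1968,\dots$*

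## References

[AGV] V. Arnold, S. Gusein-Zade, A. Varchenko, *Singularities of differentiable maps I*.

[Ba] M. Ballard, Wall crossing for derived categories of moduli spaces of sheaves on rational surfaces.

[BDLP] P. Bousseau, P. Descombes, B. Le Floch, B. Pioline, BPS dendroscopy on local $\mathbb P^2$, arXiv:2210.10712.

[BKR] T. Bridgeland, A. King, M. Reid, The McKay correspondence as an equivalence of derived categories.

[BMP] G. Beaujard, J. Manschot, B. Pioline, Vafa–Witten invariants from exceptional collections.

[BPT] C. Bu, T. Pădurariu, Y. Toda, Semiorthogonal decompositions for stacks, arXiv:2605.25976.

[Dl] G. Dloussky, Enveloppes d'holomorphie et prolongements d'hypersurfaces.

[DLP] J.-M. Drézet, J. Le Potier, Fibrés stables et fibrés exceptionnels sur $\mathbb P_2$.

[Du] B. Dubrovin, Geometry and analytic theory of Frobenius manifolds, ICM 1998.

[ES] G. Ellingsrud, S. A. Strømme, Towards the Chow ring of the Hilbert scheme of $\mathbb P^2$.

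[GK] A. Givental, B. Kim, Quantum cohomology of flag manifolds and Toda lattices.

[Ha] M. Haiman, Hilbert schemes, polygraphs and the Macdonald positivity conjecture.

[HLK] D. Halpern-Leistner, K. Kemboi, Full exceptional collections of vector bundles on rank-two linear GIT quotients.

[HLP] D. Halpern-Leistner, D. Pomerleano, Equivariant Hodge theory and noncommutative geometry.

[Ho] V. Hoskins, Stratifications associated to reductive group actions on affine spaces.

[Is] M. U. Isik, Equivalence of the derived category of a variety with a singularity category.

[Ka] Y. Kawamata, Derived categories of toric varieties.

[Ke] H. Kerner, Überlagerungen und Holomorphiehüllen.

[Kl] A. Klyachko, Moduli of vector bundles and numbers of classes.

[Ko] M. Kool, Euler characteristics of moduli spaces of torsion free sheaves on toric surfaces, arXiv:0906.3393.

[KrS] A. Krug, P. Sosna, On the derived category of the Hilbert scheme of points on an Enriques surface.

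[Ku] A. Kuznetsov, Base change for semiorthogonal decompositions.

[KuS] A. Kuznetsov, M. Smirnov, Residual categories for (co)adjoint Grassmannians of classical types.

[Ma] A. Maiorana, Moduli of semistable sheaves as quiver moduli, arXiv:1709.05555.

[Ne] L. Ness, A stratification of the null cone via the moment map, with an appendix by D. Mumford.

[NS] N. Nekrasov, S. Shatashvili, Supersymmetric vacua and Bethe ansatz.

[Or] D. Orlov, Formal completions and idempotent completions of triangulated categories of singularities.

[Po] A. Polishchuk, K-theoretic exceptional collections at roots of unity.

[Pr] A. Preygel, Thom–Sebastiani and duality for matrix factorizations.

[Se] P. Seidel, Vanishing cycles and mutation; More about vanishing cycles and mutation.

[Sh] I. Shipman, A geometric approach to Orlov's theorem.

[Te] C. Teleman, The quantization conjecture revisited.

[We] T. Weist, Torus fixed points of moduli spaces of stable bundles of rank three, arXiv:0903.0723.
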